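\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\jap}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Alph{ass}}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Analytic Smoothing Effect for Many-Body Schr\"odinger Equations with Coulomb Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation for $N$ particles with Coulomb interactions, in the field of point nuclei that are fixed or move along prescribed paths. We prove that a solution which decays exponentially at one time is real analytic, away from the collision set, at any other time near which the paths are distinct and of Gevrey class 2. Between two such times the fundamental solution is a continuous function, and it is real analytic away from the collisions. This covers all atoms and molecules, and extends to them the analytic smoothing effect known for analytic coefficients.
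\end{abstract}

\section{Introduction}

This paper deals with the regularity of the time evolution of atoms and molecules. The Hamiltonian is the $N$-body Coulomb operator, with arbitrary masses and charges, and the nuclei are allowed to move (the assumptions are given in Section~2). We show that its propagator has a continuous integral kernel, and that exponential decay of the initial state turns instantly into analyticity outside the collision set.

\vskip 0.2cm
For smooth potentials the fundamental solution is well understood. Fujiwara \cite{Fu} constructed it for short times, and Zelditch \cite{Ze} and Yajima \cite{Ya2} proved its smoothness for $t\neq0$ under growth conditions on the potential. Craig, Kappeler and Strauss \cite{CKS} began the microlocal study of the smoothing effect. Among the later results we mention those of Taira \cite{Ta} on trapping metrics and of Fujii and Ito \cite{FI} on space-time singularities.

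\vskip 0.2cm
In the analytic category, microlocal smoothing was obtained by Robbiano and Zuily \cite{RZ}, and then by Martinez, Nakamura and Sordoni \cite{MNS1}. The latter authors went on to describe the analytic wave front set in terms of the free evolution \cite{MNS2,MNS3}, and Mizuhara \cite{Mi} treated Gevrey classes. In all these works the coefficients are analytic or Gevrey on the whole space, and satisfy symbol estimates at infinity.

\vskip 0.2cm
The Coulomb potential of several particles has neither property. It is singular along planes that extend to infinity, and it does not decay along them. Its stationary theory is nevertheless highly developed: eigenfunctions are locally Lipschitz \cite{Ka}, their analytic structure at two-particle collisions is known \cite{FHHS}, and the heat kernel is continuous \cite{Si}. Much less is available for the unitary evolution. Its existence was proved by Yajima \cite{Ya1,Ya4}. The commutator method for smoothing \cite{Je1,Oz} differentiates the potential, so that a singularity stops it after finitely many steps. For the same reason Taylor expansions in time break down \cite{FLLS}. The closest results that we know are Yajima's study of the continuity of the fundamental solution for one particle in a singular potential \cite{Ya3}, and Jensen's high energy resolvent estimates for time-independent many-body operators \cite{Je2}, which bear on regularity of finite order in time. To our knowledge, analyticity was open already for the helium atom, and no smoothness was known for the kernel of several electrons in the field of moving nuclei.

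\vskip 0.2cm
Our argument has two points in common with the method of \cite{MNS2}. There the equation is conjugated by the free group, so that a coefficient $a(x)$ becomes $a^W(x+tD_x)$ and is felt only through its integral along free rays. The solution is then estimated by Gronwall's lemma, in a complex picture with a small parameter $h$, over distances of order $1/h$. The factor lost in this way is small on the scale $e^{1/h}$, which is all that matters for analyticity. Both steps have analogues here. After the conjugation the Coulomb singularities become square integrable in time, and hence negligible on short intervals. Data located at distance $1/h$ are brought into the complex picture at a cost $e^{\eta/h}$, with $\eta$ as small as we wish.

\vskip 0.2cm
We cannot use the FBI transform of \cite{MNS2}, because a Coulomb singularity creates arbitrarily large momenta. We use instead a complex contour that leaves all the singularities in place. Complex distortions for molecules are due to Hunziker \cite{Hu}, as is the change of variables that freezes the nuclei. Our contour is built from Graf's convex function \cite{Gr,DG}, which C.~G\'erard \cite{Ge} used to define many-body resonances. Here the contour moves with time. The two main new points are that the convexity of Graf's function in the scale variable controls this motion, and that the deformed equation satisfies a subelliptic estimate which the Coulomb terms do not destroy.

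\vskip 0.2cm
Section~2 contains the statements. In Section~3 we estimate the potential along the free evolution, and in Section~4 we move the equation to the complex contour. The subelliptic estimate is proved for the free operator in Section~5. In Section~6 we add the potential and deduce Gevrey bounds in time. The proofs are concluded in Section~7. Three auxiliary lemmas are proved in the Appendix.

\section{Notations and Main Results}

Let $m_1,\dots,m_N>0$. We equip $X=(\R^3)^N$ with the scalar product $\sum_j m_j\,x_j\cdot y_j$. The norm on $X$ and the operators $\nabla$, $\Delta$, $D=-i\nabla$ refer to this scalar product. We set $H_0=-\frac12\Delta$ and $D_t=-i\pa_t$, and we consider
\begin{equation}\label{eq}
i\pa_tu=(H_0+V(t))u,\qquad
V(t,x)=\sum_{i<j}\frac{e_{ij}}{|x_i-x_j|}+\sum_{j=1}^N\sum_{k=1}^K\frac{Z_{jk}}{|x_j-q_k(t)|}.
\end{equation}

\begin{ass}
The constants $e_{ij}$ and $Z_{jk}$ are real, $K\geq0$, and the paths $q_k:\R\to\R^3$ are continuous.
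\end{ass}

We call a time $t_0$ \emph{regular} if the points $q_k(t_0)$ are pairwise distinct and if, for some $C>0$,
\[
|\pa_t^lq_k(t)|\leq C^{l+1}\,l!^2\qquad\text{for all }k,\ l\text{ and all }t\text{ near }t_0.
\]
For fixed nuclei at distinct points, every time is regular. The \em{collision set} \normalfont $\Sigma(t)$ consists of the $x\in X$ at which one of the denominators in \eqref{eq} vanishes.

Each term of $V$ can be written as $e_a/|\pi_ax-q_a(t)|$. Here $\pi_a$ is the orthogonal projection onto a three-dimensional subspace $X^a$, and $q_a(t)\in X^a$ is zero for the pair interactions. We put
\[
W(t,x)=\sum_a|\pi_ax-q_a(t)|^{-1}.
\]
By a solution of \eqref{eq} we mean a distributional solution $u\in C(\R;L^2(X))$ such that $Wu\in L^2_{loc}(\R;L^2(X))$. Such solutions exist, are unique, and define a unitary propagator $U(t,s)$ (see Section~3).

\begin{thm}\label{th1}
Suppose Assumption~A. Let $\gamma>0$ and $s\in\R$, and let $t_0\neq s$ be a regular time. If $e^{\gamma|x|}u_0\in L^2(X)$, then $u(t)=U(t,s)u_0$ has the following properties.
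\begin{itemize}
\item[(i)] $u(t_0)$ is locally H\"older continuous on $X$, with any exponent less than $1$.
\item[(ii)] $u(t_0)$ is real analytic on $X\setminus\Sigma(t_0)$. More precisely, if $x_0\notin\Sigma(t_0)$, then on a neighborhood of $(t_0,x_0)$,
\[
|\pa_t^k\pa_x^\alpha u(t,x)|\leq C^{1+k+|\alpha|}\,k!^2\,\alpha!\,\|e^{\gamma|x|}u_0\|\qquad\text{for all }k,\alpha,
\]
where $C$ and the neighborhood do not depend on $u_0$.
\end{itemize}
\end{thm}

\begin{thm}\label{th2}
Suppose Assumption~A. For regular times $t\neq s$, the kernel $E(t,s;x,y)$ of $U(t,s)$ is a function, jointly continuous in $(t,s,x,y)$. It is locally H\"older continuous in $(x,y)$ with any exponent less than $1$, and real analytic in $(x,y)$ on $(X\setminus\Sigma(t))\times(X\setminus\Sigma(s))$.
\end{thm}

\begin{cor}\label{cor}
Let $t\neq s$ be regular times.
\begin{itemize}
\item[(i)] If $u_0\neq0$ and $e^{\gamma|x|}u_0\in L^2$ for some $\gamma>0$, then $U(t,s)u_0\neq0$ almost everywhere.
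\item[(ii)] For every ball $B\subset X$ there is $C>0$ such that all solutions satisfy
\[
\|u(s)\|\leq C\bigl(\|u(s)\|_{L^2(X\setminus B)}+\|u(t)\|_{L^2(X\setminus B)}\bigr).
\]
\end{itemize}
\end{cor}

\begin{rem}
In Theorem~\ref{th1} the paths need only be continuous away from $t_0$, and the nuclei may collide there. The ground state of hydrogen shows that $u(t_0)$ need not be $C^1$ on $\Sigma(t_0)$. Exponential decay cannot be weakened to $e^{-|x|^\beta}$ with $\beta<1$. Indeed, for $V=0$ and $s=0$, take $u_0=e^{-i|x|^2/2t_0}\hat g$ with $g$ compactly supported in a suitable Gevrey class. Then $u(t_0)$ has compact support.
\end{rem}

\section{Preliminaries}

As in \cite{MNS2}, we remove the free motion by setting $v(t)=e^{itH_0}u(t)$. Then \eqref{eq} becomes
\[
i\pa_tv=L(t)v,\qquad L(t)=e^{itH_0}V(t)e^{-itH_0}=\sum_ae_a\,|\pi_a(x+tD)-q_a(t)|^{-1}.
\]
The operator $L(t)$ is unbounded at each time, but $L(\cdot)f$ is square integrable in time for every $f\in L^2$. We need this fact in a form that allows a non-selfadjoint evolution in the variables orthogonal to $X^a$.

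\begin{lem}\label{kato}
Let $\Theta(t)$ be a strongly continuous contraction semigroup on a separable Hilbert space $\mathcal K$, and let $\e\geq0$. On $L^2(\R^3_y)\otimes\mathcal K$ set
\[
G(t)=e^{i(1-i\e)t\Delta_y/2}\otimes\Theta(t).
\]
Let $q$ be a continuous path in $\R^3$, and suppose that, on $J=[t_1,t_2]$,
\[
w(t)=G(t-t_1)w_1+\int_{t_1}^tG(t-t')g(t')\,dt'.
\]
Then, with a universal constant $C$,
\[
\bigl\||y-q(t)|^{-1}w\bigr\|_{L^2(J\times\R^3;\mathcal K)}\leq C\bigl(\|w_1\|+|J|^{1/2}\|g\|_{L^2(J\times\R^3;\mathcal K)}\bigr).
\]
\end{lem}

\begin{proof}
We use the endpoint Strichartz estimate in its Lorentz form \cite[Theorem~10.1]{KT},
\[
\|e^{it\Delta_y/2}f\|_{L^2(\R;L^{6,2}(\R^3))}\leq C\|f\|_{L^2}.
\]
The factor $e^{\e t\Delta_y/2}$ is a convolution with a probability measure, so it is uniformly bounded on $L^{6,2}$. Multiplication by $|y-q|^{-1}\in L^{3,\infty}$ maps $L^{6,2}$ to $L^2$, with a norm independent of $q$. Hence
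\[
\int_0^\infty\bigl\||y-q(t'+t)|^{-1}e^{i(1-i\e)t\Delta_y/2}f\bigr\|^2dt\leq C\|f\|^2
\]
for all $t'$. By expansion in an orthonormal basis, this holds for $\mathcal K$-valued $f$. We may insert $\Theta(t)$ on the left, since it is a contraction and commutes with the other two factors. This settles the case $g=0$. The general case follows from the inequalities of Minkowski and Cauchy--Schwarz.
\end{proof}

Apply the lemma to each term of $W$, with $y=\pi_ax$. On short intervals, Duhamel's formula for \eqref{eq} then defines a contraction for the norm $\sup_t\|u(t)\|+\|Wu\|_{L^2}$. This gives existence and uniqueness in both time directions, as in \cite{Ya1,Ya4}. The $L^2$ norm is conserved because $V$ is real.

To justify our computations we shall work with the parabolic problem
\begin{equation}\label{reg}
i\pa_tu^\e=\bigl((1-i\e)H_0+V(t)\bigr)u^\e,\qquad u^\e(0)=u(0),\qquad\e>0.
\end{equation}
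The same argument bounds $u^\e$ and $Wu^\e$ in $L^2((0,T)\times X)$, uniformly in $\e$. Every weak limit point of $u^\e$ as $\e\to0$ satisfies Duhamel's formula for \eqref{eq}. By uniqueness,
\begin{equation}\label{weak}
u^\e\rightharpoonup u\quad\text{in }L^2((0,T)\times X).
\end{equation}

\section{Complex Deformation}

After a translation in time, and a time reversal if necessary, we may assume $s=0<t_0$. We set $\tau=t_0/2$ and $T=t_0+1$. We fix an arbitrarily large $R_0\geq1$ such that $|q_a(t)|\leq R_0/8$ for all $a$ and all $t\in[0,T]$.

From now on, constants may depend on $R_0$, on $t_0$ and on the system, but not on the parameters $R$, $h$ and $\e$ below. In terms of the original times, they are locally uniform with respect to $s\neq t_0$.

The next lemma is a version of Graf's construction. Its proof is recalled in Appendix~\ref{appgraf}.

\begin{lem}\label{graf}
There is a smooth function $r(x,R)$ on $X\times(0,\infty)$, jointly convex in $(x,R)$, such that:
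\begin{itemize}
\item[(a)] $|\pa_{x,R}^\alpha(r-|x|^2/2)|\leq C_\alpha R^{2-|\alpha|}$ for all $\alpha$;
\item[(b)] if $\pi=\pi_a$ or $\pi=I$, then $r(x,R)=r(x-\pi x,R)$ whenever $|\pi x|\leq R$.
\end{itemize}
\end{lem}

Given $R\geq R_0$, we let the scale decrease from $R$ to $R_0$, by setting
\[
R(t)=R+(R_0-R)\min(t/\tau,1),
\]
\[
F(t,x)=\nabla_xr(x,R(t)),\qquad M(t,x)=\nabla^2_xr(x,R(t)).
\]
The matrix $M$ is symmetric and nonnegative, and it is bounded together with its $x$-derivatives. By (b), $\pi_aF=0$ for $|\pi_ax|\leq R(t)$, and therefore $|\pi_aF|\leq C|\pi_ax|$ everywhere. Also $F=0$ for $|x|\leq R(t)$. Finally, the Cauchy--Schwarz inequality for the nonnegative Hessian of $r$ in $(x,R)$ gives
\begin{equation}\label{cs}
|\pa_tF\cdot\xi|\leq C|\dot R(t)|\,|M^{1/2}\xi|\qquad\text{for all complex vectors }\xi.
\end{equation}

For small real $\theta$, the operator
\[
\mathcal U_\theta(t)f=\det(I+\theta M)^{1/2}\,f(x+\theta F(t,x))
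\]
is unitary. If $u^\e$ solves \eqref{reg}, then $w=\mathcal U_\theta(t)u^\e$ solves $i\pa_tw=H_\theta(t)w$, where
\begin{equation}\label{Htheta}
\begin{split}
H_\theta(t)={}&\frac{1-i\e}2\,D\cdot(I+\theta M)^{-2}D+\omega_\theta+V(t,x+\theta F)\\
&+i\theta\Bigl(b_\theta\cdot\nabla+\frac12\dv b_\theta\Bigr),\qquad b_\theta=(I+\theta M)^{-1}\pa_tF.
\end{split}
\end{equation}
Here $\omega_\theta$ is a bounded function, which is a rational expression in $\theta$, in $M$ and in the $x$-derivatives of $M$.

All the coefficients extend holomorphically to small complex $\theta$. For the potential, the term of index $a$ is unchanged where $|\pi_ax|\leq R(t)$. Elsewhere we have $|\pi_aF|\leq C|\pi_ax-q_a(t)|$ and $|\pi_ax-q_a(t)|\geq R_0/2$. In particular,
\begin{equation}\label{Vb}
V(t,x+\theta F)-V(t,x)\quad\text{is uniformly bounded.}
\end{equation}

We take $\theta=ih$, with $0<\e\leq h\leq h_0$ and $h_0$ small. Define the real symmetric matrices $A$ and $B$ by
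\[
A-iB=(1-i\e)(I+ihM)^{-2}.
\]
Diagonalizing $M$, we see that
\begin{equation}\label{AB}
B\geq hM+\e/2,\qquad |\pa_x^\alpha(A-I)|+|\pa_x^\alpha B|\leq C_\alpha h.
\end{equation}

\begin{prop}\label{deform}
Let $f\in L^2(X)$ be supported in $\{|x|\leq R\}$, and let $u^\e$ solve \eqref{reg} with $u^\e(0)=f$. Then the problem $i\pa_tw=H_{ih}(t)w$, $w(0)=f$, has a unique solution in
\[
\mathcal W=L^2(0,T;H^1)\cap H^1(0,T;H^{-1}).
\]
It coincides with $u^\e$ on $[0,T]\times\{|x|<R_0\}$, and
\begin{equation}\label{gron}
\sup_{0\leq t\leq T}\|w(t)\|\leq Ce^{ChR^2}\|f\|.
\end{equation}
\end{prop}

\begin{proof}
Fix $\e$ and $R$. By \eqref{AB} and Hardy's inequality, the forms of $iH_\theta(t)$ are bounded on $H^1$ and satisfy a G\aa rding inequality, uniformly for $t\in[0,T]$ and for $\theta$ in a thin convex complex neighborhood of the segment $[0,ih]$. By Lions' theorem \cite[Chapter~3]{LM}, the map
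\[
w\mapsto\bigl(i\pa_tw-H_\theta w,\;w(0)\bigr)
\]
is an isomorphism from $\mathcal W$ onto $L^2(0,T;H^{-1})\times L^2$. It depends holomorphically on $\theta$, and so does the solution $w_\theta$ with initial value $f$.

For real $\theta$ we have $\mathcal U_\theta(0)f=f$, and hence $w_\theta=\mathcal U_\theta(t)u^\e$. Thus $w_\theta=u^\e$ for $|x|<R_0$. By analytic continuation this remains true at $\theta=ih$.

Since $M$ commutes with $(I+ihM)^{-1}$, \eqref{cs} gives $|b_{ih}\cdot\nabla w|\leq C|\dot R||M^{1/2}\nabla w|$. We also have $|\dv b_{ih}|\leq C|\dot R|$. As $V$ is real, \eqref{Vb} and \eqref{AB} yield
\begin{align*}
\pa_t\|w\|^2&=2\Im\jap{H_{ih}w,w}\\
&\leq-h\|M^{1/2}\nabla w\|^2+Ch|\dot R|\,\|M^{1/2}\nabla w\|\,\|w\|+C(1+h|\dot R|)\|w\|^2\\
&\leq C(1+h\dot R^2)\|w\|^2 .
\end{align*}
Since $\int_0^T\dot R^2dt\leq R^2/\tau$, Gronwall's lemma gives \eqref{gron}.
\end{proof}

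We shall choose $R=\eta/h$, so that the exponent in \eqref{gron} is $C\eta^2/h$, while the data at this distance have size $e^{-\gamma\eta/h}$.

\section{The Free Case}

For $t>\tau$ we have $R(t)=R_0$. Then $F$ and $M$ depend neither on $t$ nor on $R$, and $b_\theta=0$. By \eqref{Htheta} and \eqref{Vb}, $H_{ih}(t)$ differs by a bounded function from $P+V(t)$, where
\[
P=\frac12D\cdot(A-iB)D.
\]
The damping $B$ degenerates near the origin and along all the collision planes. Free particles of high energy are nevertheless absorbed, as the next estimate shows. The proof is a positive commutator argument of the usual nontrapping type.

\begin{prop}\label{free}
If $h_0$ is small enough, then for all $E\in\R$ and $w\in H^2(X)$,
\[
\|w\|_{H^1}\leq C\bigl(\|(P-E)w\|+h^{-1}\|w\|\bigr).
\]
\end{prop}

\begin{proof}
By density we may assume that $w$ is a Schwartz function with $\|w\|=1$. Put $f=(P-E)w$. The real part of $\jap{f,w}$ gives
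\[
\|\nabla w\|^2\leq C\bigl(\max(E,0)+\|f\|\bigr).
\]
It is therefore enough to prove that $\|f\|\geq\kappa\lambda$ when $E=\lambda^2$ and $\lambda\geq1/h$, for some constant $\kappa\in(0,1)$.

Suppose that $\|f\|\leq\kappa\lambda$. By \eqref{AB}, $P$ is a small perturbation of $H_0$. Thus
\[
\|w\|_{H^2}\leq C\lambda^2,\qquad\|w\|_{H^1}\leq C\lambda,\qquad\|\nabla w\|^2\geq\lambda^2,
\]
where the last inequality comes again from $\Re\jap{f,w}$. Write $P=P_1-iP_2$, with $P_1=\frac12D\cdot AD$ and $P_2=\frac12D\cdot BD\geq0$. The imaginary part of $\jap{f,w}$ gives
\begin{equation}\label{d1}
\jap{P_2w,w}\leq\kappa\lambda,\qquad\jap{M\nabla w,\nabla w}\leq2\kappa\lambda/h\leq2\kappa\lambda^2 .
\end{equation}

By Lemma~\ref{graf}(a), the vector field $G=x-F$ is bounded together with all its derivatives. Set $\Gamma=\frac12(G\cdot D+D\cdot G)$. Since $[P,\Gamma]$ is of second order with bounded coefficients,
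\begin{equation}\label{d2}
\begin{split}
\jap{P_2\Gamma w,\Gamma w}&=-\Im\jap{(P-E)\Gamma w,\Gamma w}\\
&=-\Im\bigl(\jap{f,\Gamma^2w}+\jap{[P,\Gamma]w,\Gamma w}\bigr)\leq C\lambda^3.
\end{split}
\end{equation}
Now $P_1w=f+Ew+iP_2w$, and $\jap{w,\Gamma w}$ is real. By \eqref{d1}, \eqref{d2} and the Cauchy--Schwarz inequality for $P_2$,
\[
|\jap{i[P_1,\Gamma]w,w}|=2|\Im\jap{P_1w,\Gamma w}|\leq C\kappa^{1/2}\lambda^2 .
\]
On the other hand, $i[H_0,\Gamma]$ equals $D\cdot(I-M)D$ plus a bounded function, and $[P_1-H_0,\Gamma]$ is of second order with coefficients $O(h)$. Hence
\[
\jap{i[P_1,\Gamma]w,w}\geq\|\nabla w\|^2-\jap{M\nabla w,\nabla w}-Ch\lambda^2-C\geq(1-2\kappa-Ch)\lambda^2 .
\]
The last two inequalities are incompatible if $\kappa$ and $h_0$ are small.
\end{proof}

Let $\mathcal D=H^1(\R;L^2)\cap L^2(\R;H^2)$. In the rest of this section and in the next one, $\|\cdot\|_j$ is the norm of $L^2(dt;H^j(X))$. The Fourier transform in time turns Proposition~\ref{free} into
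\begin{equation}\label{subfree}
\|w\|_1\leq C\bigl(\|(D_t+P)w\|_0+h^{-1}\|w\|_0\bigr),\qquad w\in\mathcal D.
\end{equation}

\section{Gevrey Estimates in Time}

Let $I=[t_0-\delta,t_0+\delta]\subset(\tau,T)$, with $\delta\leq1/2$. We first add the potential to \eqref{subfree}. Hardy's inequality bounds $\|Ww\|_0$ by $C\|w\|_1$, but with a constant that is not small. The smallness comes from Lemma~\ref{kato}.

\begin{prop}\label{sub}
If $\delta$ is small enough, independently of $h$ and $\e$, then every $w\in\mathcal D$ supported in $I\times X$ satisfies
\[
\|w\|_1\leq C\bigl(\|(D_t+H_{ih}(t))w\|_0+h^{-1}\|w\|_0\bigr).
\]
\end{prop}

\begin{proof}
Fix $a$, and write $x=(y,x')$ with $y=\pi_ax$. By Lemma~\ref{graf}(b), on the tube $\{|y|<R_0\}$ the operator $P$ coincides with
\[
P^a=-\frac{1-i\e}2\Delta_y+P',
\]
where $P'$ acts on $x'$ only and has coefficients independent of $y$. The operator $P'+\frac12\Delta_{x'}$ has nonpositive imaginary part, and it has relative bound $O(h)$ with respect to $\Delta_{x'}$. Therefore $e^{-itP'}$ is a contraction semigroup.

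Let $\chi(y)$ be a cutoff supported in the tube and equal to $1$ for $|y|\leq R_0/2$. With $g=(D_t+P)w$, we have
\[
(D_t+P^a)(\chi w)=\chi g+[P^a,\chi]w.
\]
We apply Lemma~\ref{kato} to $\chi w$, and note that $|y-q_a(t)|^{-1}$ is bounded on the support of $1-\chi$. Summing over $a$ and using \eqref{subfree}, we obtain
\[
\|Ww\|_0\leq C\delta^{1/2}\bigl(\|g\|_0+\|w\|_1\bigr)+C\|w\|_0\leq C\delta^{1/2}\|g\|_0+Ch^{-1}\|w\|_0 .
\]
Moreover,
\[
\|g\|_0\leq\|(D_t+H_{ih})w\|_0+C\|Ww\|_0+C\|w\|_0 .
\]
For small $\delta$ the term $\delta^{1/2}\|g\|_0$ is absorbed, and \eqref{subfree} gives the result.
\end{proof}

Next we freeze the nuclei, following \cite{Hu}. This is the first place where the regularity of $t_0$ is used. Choose $\chi_k\in C_0^\infty(\R^3)$ equal to $1$ near $q_k(t_0)$, with disjoint supports on which $m_j^{1/2}|y|\leq R_0/4$ for all $j$. For $q=(q_1,\dots,q_K)$ near $q(t_0)$, set
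\[
\phi_q(y)=y+\sum_k\chi_k(y)(q_k-q_k(t_0)),\qquad\Phi_q(x)=(\phi_q(x_1),\dots,\phi_q(x_N)).
\]
For real $q$ these maps are diffeomorphisms, and $\phi_q(q_k(t_0))=q_k$. We define the unitary operator $S(t)$ and the operator $\tilde H(t)$ by
\[
S(t)f=(\det d\Phi_{q(t)})^{1/2}f\circ\Phi_{q(t)},\qquad
S(t)(D_t+H_{ih}(t))S(t)^{-1}=D_t+\tilde H(t).
\]

\begin{lem}\label{freeze}
If $\delta$ and $h_0$ are small enough, then for $t$ in a neighborhood of $I$,
\begin{gather*}
\|\pa_t^j\tilde H(t)\|_{H^2\to L^2}+\|\pa_t^j\tilde H(t)\|_{H^1\to H^{-1}}\leq C_0^{j+1}j!^2,\\
\|f\|_{H^2}\leq C\bigl(\|\tilde H(t)f\|+\|f\|\bigr).
\end{gather*}
Moreover, Proposition~\ref{sub} holds with $\tilde H$ in place of $H_{ih}$.
\end{lem}

\begin{proof}
The map $\Phi_q$ moves a particle only inside the tube on which $r$ does not depend on that particle. Hence $F$, $M$ and $\omega_{ih}$ are invariant under composition with $\Phi_q$. It follows that, apart from the Coulomb terms, the coefficients of $\tilde H$ are holomorphic functions of $q(t)$ and affine functions of $\dot q(t)$, bounded together with their $x$-derivatives.

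Write $F=(F_1,\dots,F_N)$. The Coulomb terms are multiples of $(z\cdot z)^{-1/2}$, where
\[
z=\phi_q(x_i)-\phi_q(x_j)+ih(F_i-F_j)\quad\text{or}\quad z=\phi_q(x_j)-\phi_q(q_k(t_0))+ihF_j .
\]
Let $z_0=x_i-x_j$ in the first case, and $z_0=x_j-q_k(t_0)$ in the second. In both cases, and also for complex $q$,
\[
|z-z_0|\leq C\bigl(|q-q(t_0)|+h\bigr)|z_0| .
\]
These terms are therefore holomorphic in $q$ and bounded by $C/|z_0|$. By Hardy's inequality they are bounded from $H^1$ to $L^2$.

Since a holomorphic function of Gevrey-2 functions is Gevrey-2, the first estimate follows. The second one holds because the principal part of $\tilde H$ is close to $H_0$, and the other terms are bounded from $H^1$ to $L^2$. The last assertion holds because $S(t)^{\pm1}$ preserve the functions of $\mathcal D$ supported in $I\times X$, and are uniformly bounded on $H^1$.
\end{proof}

Let $w$ be as in Proposition~\ref{deform}, and set $v=S(t)w$, so that $(D_t+\tilde H(t))v=0$. For $\e>0$ this equation is parabolic, and its forms depend smoothly on $t$. Difference quotients in $t$ show that $v$ is $C^\infty$ near $I$ with values in $H^1$. By the equation and Lemma~\ref{freeze}, it is also $C^\infty$ with values in $H^2$. We now give bounds that are uniform in $\e$. All norms are taken over $I$, and we set $\zeta(t)=\delta^2-(t-t_0)^2$.

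\begin{prop}\label{gevrey}
There is a constant $L$ such that, for all integers $m\geq1/h$ and $0\leq k\leq m$,
\[
\|\zeta^{2k}\pa_t^kv\|_0\leq(Lm)^{2k}\|v\|_0 .
\]
\end{prop}

\begin{proof}
Set $v_k=\pa_t^kv$. Differentiating the equation, we get
\begin{equation}\label{vk}
iv_{k+1}=\tilde Hv_k+g_k,\qquad g_k=\sum_{j=1}^k\binom kj(\pa_t^j\tilde H)v_{k-j}.
\end{equation}
Define
\[
a_k=\|\zeta^{2k}v_k\|_0,\quad b_k=\|\zeta^{2k+1}v_k\|_1,\quad c_k=\|\zeta^{2k+2}v_k\|_2,\quad d_k=\|\zeta^{2k}g_k\|_0 .
\]
For $k\leq m$ we have the three inequalities
\begin{align}
b_k&\leq C(ma_k+d_k),\label{i1}\\
c_k&\leq C(a_{k+1}+a_k+d_k),\label{i2}\\
a_{k+1}^2&\leq Cb_kb_{k+1}+d_k^2.\label{i3}
\end{align}
The first is the subelliptic estimate of Lemma~\ref{freeze}, applied to $\zeta^{2k+1}v_k$ extended by zero outside $I$. The second is the elliptic estimate of the same lemma, combined with \eqref{vk}. For the third, we take the scalar product of \eqref{vk} with $\zeta^{4k+4}v_{k+1}$, and use that $\tilde H$ is bounded from $H^1$ to $H^{-1}$.

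Put $\Lambda=Lm$, with $L^2\geq2C_0$, and
\[
Q=\max_{0\leq k\leq m}\Lambda^{-2k}a_k,\qquad Q'=\max_{0\leq k<m}\Lambda^{-2k-2}c_k .
\]
In what follows $C$ does not depend on $L$. Since $\binom kjj!^2\leq m^{2j-1}$ for $1\leq j\leq k\leq m$, we have
\[
d_k\leq\sum_{j=1}^km^{2j-1}C_0^{j+1}c_{k-j}\leq2C_0^2\,Q'm\Lambda^{2k}\qquad(k\leq m).
\]
By \eqref{i2}, $Q'\leq CQ+CL^{-2}Q'$. Thus $Q'\leq CQ$ for large $L$. Then \eqref{i1} gives $b_k\leq CQm\Lambda^{2k}$ for $k\leq m$, and \eqref{i3} gives
\[
a_{k+1}^2\leq CQ^2m^2\Lambda^{4k+2}=CL^{-2}Q^2\Lambda^{4k+4}\qquad(k<m).
\]
If $L$ is large, we conclude that $\Lambda^{-2k}a_k\leq Q/2$ for $1\leq k\leq m$. As $Q$ is finite, it follows that $Q=a_0$.
\end{proof}

\section{Completion of the Proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Let $\mathcal B=\{|x|<R_0/2\}$. We may assume that $\Phi_{q(t)}(\mathcal B)\subset\{|x|<R_0\}$ for $t\in I$. Let $I'$ be the middle half of $I$.

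Write $u_0=\sum_{l\geq0}f_l$, where $f_l$ is the restriction of $u_0$ to $\{l\leq|x|<l+1\}$, and set $\mathcal N=\|e^{\gamma|x|}u_0\|$. We apply Propositions~\ref{deform} and~\ref{gevrey} to $f_l$, with
\[
R=R_l:=R_0+l+1,\qquad h=\eta/R_l,\qquad m=k+\lceil1/h\rceil .
\]
Here $\eta\leq h_0$ is fixed so small that the exponent in \eqref{gron} is at most $\gamma R_l/2$. On $\mathcal B$ we have $v=S(t)u^\e$. Letting $\e\to0$ and using \eqref{weak}, we obtain
\[
\|\pa_t^k\,S(t)U(t,0)f_l\|_{L^2(I'\times\mathcal B)}\leq C^{k+1}(k+l+1)^{2k}e^{-\gamma l/2}\mathcal N,
\]
where $C$ now depends on $\gamma$. The sum of the right-hand side over $l$ is at most $C^{k+1}k!^2\mathcal N$, with a new constant $C$. By Sobolev's inequality in $t$,
\begin{equation}\label{main}
\sup_{t\in I'}\|\pa_t^k\,S(t)u(t)\|_{L^2(\mathcal B)}\leq C^{k+1}k!^2\mathcal N\qquad\text{for all }k.
\end{equation}

Since $R_0$ is arbitrarily large, (i) follows from \eqref{main} and Lemma~\ref{holder} below.

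For (ii), we choose $R_0$ so that $x_0\in\mathcal B$. We choose the $\chi_k$ with supports that contain none of the $N$ components of $x_0$. Then $S(t)u(t)=u(t)$ near $x_0$. Near $(t_0,x_0)$ the potential is a holomorphic function of $(q(t),x)$, so that
\[
|\pa_t^k\pa_x^\alpha V|\leq C^{1+k+|\alpha|}k!^2\alpha! .
\]
Thus (ii) follows from \eqref{main} and Lemma~\ref{analytic} below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Let $t_0\neq s_0$ be regular. Let $S(t)$ and $S'(s)$ be the operators of Section~6 associated with these two times. For $(t,s)$ near $(t_0,s_0)$, consider the operator on $L^2(\mathcal B)$
\[
\mathcal T(t,s)=1_{\mathcal B}\,S(t)U(t,s)S'(s)^{-1}1_{\mathcal B}.
\]
By \eqref{main}, all the derivatives $\pa_t^k\mathcal T$ are bounded in operator norm, locally uniformly in $(t,s)$. Since $U(t,s)^*=U(s,t)$, the same is true of $\pa_s^l\mathcal T$. Applying the ellipticity of $\pa_t^{2p}+\pa_s^{2p}$, for all $p$, to the matrix elements of $\mathcal T$, we see that $\mathcal T$ is jointly smooth in operator norm.

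Fix a ball $\mathcal B'\Subset\mathcal B$ and $0<\sigma<1$. For $f\in L^2(\mathcal B)$, the function $t\mapsto\pa_s^l\mathcal Tf$ satisfies the hypotheses of Lemma~\ref{holder}. Hence $\pa_t^k\pa_s^l\mathcal T$ is bounded from $L^2(\mathcal B)$ to $C^\sigma(\mathcal B')$. Let $\|\cdot\|_*$ be the norm dual to that of $C^\sigma(\mathcal B')$. By duality,
\[
\|\pa_t^k\pa_s^l\mathcal T^*g\|_{L^2(\mathcal B)}\leq C_{k,l}\|g\|_*,\qquad g\in L^2(\mathcal B').
\]
We apply Lemma~\ref{holder} again, this time to $s\mapsto\pa_t^k\mathcal T^*g$, and obtain
\[
\|\pa_t^k\pa_s^l\mathcal T^*g\|_{C^\sigma(\mathcal B')}\leq C_{k,l}\|g\|_* .
\]
For $x\in\mathcal B'$, the Dirac mass $\delta_x$ is a limit of functions of $L^2(\mathcal B')$ for the norm $\|\cdot\|_*$, and $\|\delta_x-\delta_{x'}\|_*\leq|x-x'|^\sigma$. Thus the kernel of $\mathcal T$ on $\mathcal B'\times\mathcal B'$ is the function $\overline{(\mathcal T^*\delta_x)(y)}$. It is $\sigma$-H\"older in $(x,y)$ and Lipschitz in $(t,s)$. Undoing the two changes of variables gives the continuity statements.

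Finally, let $\Omega$ and $\Omega'$ be small balls whose closures do not meet $\Sigma(t)$ and $\Sigma(s)$ respectively. Theorem~\ref{th1}(ii), for data supported in $\Omega'$, shows that
\[
\|\pa_x^\alpha E\|_{L^2(\Omega\times\Omega')}\leq C^{1+|\alpha|}\alpha! .
\]
The same bound holds for $\pa_y^\alpha E$, by taking adjoints. Let $\psi_p$ be a bounded sequence of cutoffs in $\Omega\times\Omega'$, equal to $1$ near a given point, with $|\pa^\alpha\psi_p|\leq(Cp)^{|\alpha|}$ for $|\alpha|\leq p$. Integrating by parts $p$ times in one coordinate at a time, we get
\[
|\xi|^p\,|\widehat{\psi_pE}(\xi)|\leq C(Cp)^p,\qquad\xi\in X\times X.
\]
This is the Fourier criterion for analyticity \cite[Proposition~8.4.2]{Ho}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The set $\Sigma(t)$ is a finite union of planes of codimension $3$, so its complement is connected. Hence (i) follows from Theorem~\ref{th1}(ii) and the unitarity of $U(t,s)$.

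For (ii) we use the compactness argument of Amrein and Berthier \cite{AB}. By Theorem~\ref{th2}, the operator $1_BU(t,s)1_B$ is compact, so its norm $\mu$ is attained. If $\mu=1$, some nonzero solution is supported in $B$ at both times, which contradicts (i). Thus $\mu<1$, and it remains to note that
\[
\|u(s)\|=\|u(t)\|\leq\|u(t)\|_{L^2(X\setminus B)}+\|u(s)\|_{L^2(X\setminus B)}+\mu\|u(s)\|.\qedhere
\]
\end{proof}

\appendix
\vskip 1cm
\centerline{\bf APPENDIX}

\section{Auxiliary Results}

The arguments of this appendix are adaptations of classical ones. They are included to keep the paper self-contained.

\subsection{Graf's Convex Function}\label{appgraf}

We prove Lemma~\ref{graf}, following \cite{Gr} and \cite[Section~5.2]{DG}. Let $\mathcal Y$ be the finite family consisting of $\{0\}$, $X$, and all the sums of spaces $X^a$. Let $\pi_Y$ be the orthogonal projection onto $Y\in\mathcal Y$. There is $C_1$ such that
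\[
|\pi_{Y+Y'}x|^2\leq C_1\bigl(|\pi_Yx|^2+|\pi_{Y'}x|^2\bigr)\qquad(Y,Y'\in\mathcal Y).
\]
Fix $\beta>3C_1+2$. Let $\varphi(c)$ be a smooth probability density on $\R^{\mathcal Y}$, supported where $\beta^{\dim Y}\leq c_Y\leq2\beta^{\dim Y}$ for all $Y$. We set
\[
r(x,R)=\frac12\int\max_{Y\in\mathcal Y}\bigl(|x-\pi_Yx|^2+c_YR^2\bigr)\,\varphi(c)\,dc .
\]
This is an average of maxima of convex functions of $(x,R)$, so it is convex.

We can also write
\[
r-\frac{|x|^2}2=\frac{R^2}2\,\Psi\Bigl(\bigl(-|\pi_Yx|^2/R^2\bigr)_{Y}\Bigr),\qquad\Psi(p)=\int\max_Y(p_Y+c_Y)\,\varphi(c)\,dc .
\]
The function $\Psi$ is smooth, and its derivatives of order at least one are bounded. At the points where it is evaluated, $p_Y\leq p_{\{0\}}=0$, so $\Psi$ itself is bounded there. Any derivative involving $\pa_{p_Y}$ vanishes when $p_Y<p_{\{0\}}-2\beta^{\dim X}$. Hence $|\pi_Yx|\leq CR$ in each nonzero term of the chain rule that involves $Y$. This proves (a).

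For (b), suppose that $|\pi_Yx|\leq R$, and let $Y'$ maximize $c_{Y'}R^2-|\pi_{Y'}x|^2$. Put $d=\dim Y'$. Comparison with $\{0\}$ gives $|\pi_{Y'}x|^2\leq2\beta^dR^2$. If $Y\not\subset Y'$, then
\[
c_{Y+Y'}R^2-|\pi_{Y+Y'}x|^2\geq\bigl(\beta^{d+1}-C_1(1+2\beta^d)\bigr)R^2>2\beta^dR^2,
\]
which contradicts maximality. So only the spaces $Y'\supset Y$ contribute to the maximum. For these, $x-\pi_{Y'}x$ does not depend on $\pi_Yx$. \qed

\subsection{Continuity Across the Collisions}

Here $\tilde H(t)$ denotes the operator of Section~6 with $h=\e=0$.

\begin{lem}\label{holder}
Let $\mathcal B'\Subset\mathcal B$ be a ball and let $0<\sigma<1$. There is an integer $k_0$ such that every distributional solution $v\in C^\infty(I';L^2(\mathcal B))$ of $(D_t+\tilde H(t))v=0$ satisfies
\[
\|\pa_t^kv(t)\|_{C^\sigma(\mathcal B')}\leq C_k\sum_{j\leq k+k_0}\|\pa_t^jv(t)\|_{L^2(\mathcal B)} .
\]
\end{lem}

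\begin{proof}
We regard \eqref{vk}, at fixed $t$, as an elliptic equation for $v_k=\pa_t^kv$. By the proof of Lemma~\ref{freeze}, each $\pa_t^j\tilde H$ is the sum of a second order operator with smooth coefficients and of finitely many potentials $Q(y,x')$. These satisfy $|Q|\leq C/|y|$, in suitable affine coordinates with $y\in\R^3$.

By Hardy's inequality, such a potential maps $L^2$ to $H^{-1}$. Induction on $k$ therefore gives $v_k\in H^1_{loc}$ for all $k$.

Next, $Q=\dv_y\Xi$, where the vector field
\[
\Xi=y\int_0^1Q(\rho y,x')\rho^2d\rho
\]
is bounded. Let $2\leq p<p_1<\infty$, with $1/p_1\geq1/p-1/(3N)$. For $f\in W^{1,p}_{loc}$, Sobolev's embedding shows that
\[
Qf=\dv_y(\Xi f)-\Xi\cdot\nabla_yf\in W^{-1,p_1}_{loc}.
\]
Suppose that all the $v_k$ belong to $W^{1,p}_{loc}$. Then \eqref{vk}, interior elliptic regularity and induction on $k$ show that they all belong to $W^{1,p_1}_{loc}$. The bound for $v_k$ involves only $v_0,\dots,v_{k+1}$. After finitely many steps $p$ is so large that $W^{1,p}_{loc}\subset C^\sigma_{loc}$.
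\end{proof}

\subsection{From Gevrey Regularity in Time to Analyticity in Space}

\begin{lem}\label{analytic}
Let $\Omega$ be a ball of radius $\rho_0$, and let $u$ solve $i\pa_tu=(H_0+V)u$ in $I'\times\Omega$. Suppose that, for $t\in I'$ and all $k,\alpha$,
\[
\sup_\Omega|\pa_t^k\pa_x^\alpha V|\leq C^{1+k+|\alpha|}k!^2\alpha!,\qquad\|\pa_t^ku(t)\|_{L^2(\Omega)}\leq\mathcal NC^kk!^2 .
\]
Then $|\pa_t^k\pa_x^\alpha u|\leq\mathcal NC_2^{1+k+|\alpha|}k!^2\alpha!$ on the concentric ball of radius $\rho_0/4$, with $C_2$ independent of $u$.
\end{lem}

\begin{proof}
We use the method of nested balls. Fix $t$ and put $u_k=\pa_t^ku(t)$. These functions satisfy
\[
\Delta u_k=-2iu_{k+1}+2\pa_t^k(Vu),
\]
so they are smooth by elliptic regularity. Fix an integer $m\geq1$. For $0\leq l\leq m$, let $\Omega_l$ be the concentric ball of radius $\rho_0(1-l/2m)$, and set
\[
\nu_l=\max\bigl\{(Lm)^{-|\alpha|-2k}\|\pa_x^\alpha u_k\|_{L^2(\Omega_l)}\ ;\ |\alpha|\leq l,\ k\leq m-l\bigr\}.
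\]
We fix $L$ large, independently of $m$. Then $\nu_0\leq\mathcal N$.

Let $|\alpha|\leq l$ and $k\leq m-l-1$. In Leibniz' formula we use $\binom kjj!^2\leq m^{2j}$ and $\binom\alpha{\alpha'}\alpha'!\leq m^{|\alpha'|}$, and we sum a geometric series. This gives
\[
\|\Delta\pa_x^\alpha u_k\|_{L^2(\Omega_l)}\leq C\nu_l(Lm)^{|\alpha|+2k+2}.
\]
Caccioppoli's inequality,
\[
\|\nabla f\|_{L^2(\Omega_{l+1})}\leq C\bigl(m^{-1}\|\Delta f\|_{L^2(\Omega_l)}+m\|f\|_{L^2(\Omega_l)}\bigr),
\]
then yields $\nu_{l+1}\leq C'\nu_l$, with $C'$ independent of $l$ and $m$. Taking $l=|\alpha|$ and $m=|\alpha|+k$, we obtain the required bounds in $L^2$ of the ball of radius $\rho_0/2$. Sobolev's inequality concludes the proof.
\end{proof}

\end{document}
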